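\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Exp}{Exp}

\begin{document}

\title{The Jacobian inequality for general cost functions
and the topology of the sample space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sei showed that the Jacobian determinant of a gradient map on the round sphere
is log-concave in the potential, and obtained statistical models with concave
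log-likelihood. We ask on which closed manifolds this inequality can hold when
the cost function and the reference density may be chosen freely, subject to
regularity conditions that every squared distance satisfies.
Although no Riemannian metric is given, the inequality forces the three classical
consequences of non-negative sectional curvature: the fundamental group is
virtually abelian, the manifold is flat or admits positive scalar curvature,
and the Betti numbers are bounded in terms of the dimension.
This answers the question in dimensions up to three and excludes some exotic spheres.
The main tool is a Calabi--Yau theorem for costs of non-negative cross-curvature,
which allows conjugate points on the cut locus.
We also construct non-Riemannian costs that satisfy the inequality.
\end{abstract}

\section{Introduction}

On a closed Riemannian manifold, optimal transport for the squared distance
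is carried out by gradient maps of cost-convex potentials \citep{mccann}.
\citet{sei} found that on the round sphere the Jacobian determinant of such a map
is a log-concave function of the potential.
Pulling back the uniform measure then gives a statistical model with an explicit
density, an exact sampler and a concave log-likelihood.
Sei asked whether this \textit{Jacobian inequality} extends to other Riemannian
manifolds. For the statistician, however, only the sample space is prescribed.
Any cost and any reference density would serve as well.
The underlying question is therefore which manifolds carry \textit{some} cost
and density satisfying the inequality.
In this paper we show that such manifolds obey the splitting theorem of
\citet{cg}, the scalar curvature obstructions of \citet{lich} and \citet{hitchin},
and the Betti number theorem of \citet{gromov} (Theorem~\ref{thm:main}).

The question belongs to the regularity theory of optimal transport initiated by
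\citet{mtw}. For the squared distance, their curvature condition implies
non-negative sectional curvature \citep{loeper}, so the classical obstructions apply.
Recent preprints show that it also implies convexity of the injectivity domains
and H\"older continuity of optimal maps \citep{openai}.
The stronger condition of non-negative cross-curvature \citep{km10,km12}
characterizes convexity of the set of potentials \citep{fkm11}.
For general costs these conditions do not give the classical obstructions:
every closed hyperbolic manifold has a cost of non-negative cross-curvature
(Example~\ref{ex:hyp}).
We know of no earlier topological obstruction to the Jacobian inequality
for general costs.

Our method is to construct a canonical Riemannian metric from the cost and the
density, by solving a Monge--Amp\`ere equation (Theorem~\ref{thm:CY}).
This is an analogue of the theorem of \citet{yau}.
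For flat affine structures the equation was solved by \citet{chengyau}, and for
the Euclidean cost the resulting Ricci bound is essentially that of
\citet{kolesnikov}, who follows an idea of Calabi.
The new analytic difficulty is that the coefficients blow up at conjugate points,
so the solution must be kept away from the cut locus.
For the transport equation on products of spheres, this difficulty was
treated by \citet{fkm13}.
The Betti number bound has a separate proof, in which we count the critical
points of a sum of random potentials.

For directional statistics, the result determines exactly the sample spaces of
dimension at most three on which Sei's construction works.
In higher dimensions it shows that the answer depends on the smooth structure.
In the positive direction, we construct suitable costs on all bundles of projective
spaces that arise from vector bundles over a projective space, when the base and
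fibre have dimension at least three (Theorem~\ref{thm:bundle}).

Section~\ref{sec:main} contains the definitions and the main theorem.
Section~\ref{sec:appl} gives the statistical consequences and the examples.
The proofs are collected in Section~\ref{sec:proof},
and open questions are discussed in Section~\ref{sec:disc}.

\section{Main theorem}\label{sec:main}

Throughout, $M$ is a closed connected smooth manifold of dimension $n$.

\begin{defn}[Tame cost]
A function $c:M\times M\to[0,\infty)$ is a \textit{tame cost} if it is locally
semiconcave, vanishes exactly on the diagonal, and is smooth on an open set
$\cR$ with the following properties.
\begin{itemize}
\item[(C1)] The maps $(x,y)\mapsto(x,-d_xc)$ and $(x,y)\mapsto(y,-d_yc)$ are
diffeomorphisms from $\cR$ onto open sets $\Omega,\Omega^*\subset T^*M$.
The fibres $\Omega^*_y$ are star-shaped about $0$.
\item[(C2)] If $(x,y)\notin\cR$, then no $C^2$ function touches $c(\cdot,y)$ from
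below at $x$, and none touches $c(x,\cdot)$ from below at $y$.
\item[(C3)] For some Riemannian metric $g_0$ and some constant $\Lambda$, the form
$\Lambda g_0-\nabla_y^2c$ is positive definite on $\cR$.
Its inverse $N(y,q)$, viewed as a function on $\Omega^*$, extends smoothly to a
neighbourhood of $\overline{\Omega^*}$. At each point of $\overline{\Omega^*}$,
the radial derivative $\dot N=q\cdot\partial_qN$ is negative definite on $\ker N$.
\end{itemize}
\end{defn}

The complement of $\cR$ plays the role of the cut locus, and (C3) says that the
Hessian has only simple poles at conjugate points.
The cost need not be symmetric, and no curvature condition is involved.

\begin{lem}\label{lem:riem}
For every Riemannian metric on $M$, the cost $d^2/2$ is tame.
\end{lem}

Fix a tame cost. It is Lipschitz, so $\Omega$ and $\Omega^*$ are bounded.
Let $\Exp_x$ be the inverse of $y\mapsto-d_xc(x,y)$. In local coordinates put
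\[
 A(x,p)=D_x^2c(x,\Exp_xp),\qquad
 W[\phi]=D^2\phi+A(x,d\phi).
\]
The form $W[\phi]$ does not depend on the coordinates.
The \textit{gradient map} of $\phi$ is $G_\phi(x)=\Exp_xd\phi(x)$.
We call a smooth function $\phi$ \textit{admissible} if $d\phi(x)\in\Omega_x$
and $W[\phi]>0$ everywhere.
By (C2) the diagonal lies in $\cR$, and $A(x,0)=-D_xD_yc(x,x)>0$,
so $0$ is admissible.
Exchanging the two variables gives $B(y,q)=D_y^2c$, the form
$W^*[\psi]=D^2\psi+B(y,d\psi)$, the map $G^*_\psi$, and the notion of a
\textit{dual admissible} function.

The \textit{cross-curvature} is the tensor
\begin{equation}\label{eq:S}
 S_{ijkl}=-c_{ij\bar k\bar l}+c_{ij\bar m}\,c^{\bar ma}\,c_{a\bar k\bar l}
\end{equation}
on $\cR$. Here plain indices on $c$ denote $x$-derivatives, barred indices denote
$y$-derivatives, and $(c^{\bar ma})$ is the inverse of $(c_{a\bar m})$.
It is \textit{non-negative} if $S(\xi,\xi;\eta,\eta)\geq0$ for all $\xi,\eta$.
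By the chain rule, this number is minus the second derivative of $A(\xi,\xi)$
in the $p$-direction corresponding to $\eta$. Thus the condition means that
$A$ is locally concave in $p$. By the symmetry of \eqref{eq:S}, it also means that
$B$ is locally concave in $q$.

Let $\nu$ be a smooth positive probability density on $M$, the
\textit{reference density}. Let $\sigma(x,p)\,dp$ be its pull-back by $\Exp_x$.
Since $DG_\phi=(D_p\Exp_x)W[\phi]$, the pull-back of $\nu$ by $G_\phi$ has density
\begin{equation}\label{eq:J}
 J_\phi(x)=\sigma(x,d\phi(x))\det W[\phi](x)
\end{equation}
wherever $W[\phi]\geq0$. We take \eqref{eq:J} as the definition of $J_\phi$.
A real function is \textit{$c$-convex} if it is a supremum of functions
$\mathrm{const}-c(\cdot,y)$. If it is also smooth near $x$, then
$d\phi(x)\in\Omega_x$ and $W[\phi](x)\geq0$, by compactness and (C2).

\begin{defn}[Jacobian inequality]
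The pair $(c,\nu)$ satisfies the \textit{Jacobian inequality} if the following holds.
Whenever $\phi_0,\phi_1$ are $c$-convex and smooth near $x$, and
$\phi_t=(1-t)\phi_0+t\phi_1$ with $0<t<1$, we have $d\phi_t(x)\in\Omega_x$ and
\[
 J_{\phi_t}(x)\ \geq\ J_{\phi_0}(x)^{1-t}J_{\phi_1}(x)^t .
\]
\end{defn}

\begin{lem}[Pointwise form]\label{lem:pointwise}
The Jacobian inequality holds if and only if, for every $x$, the set $\Omega_x$ is
convex and both $A(x,\cdot)$ and $\log\sigma(x,\cdot)$ are concave on it.
\end{lem}

We can now state the main result.

\begin{thm}[Topological obstructions]\label{thm:main}
Suppose that some tame cost and some reference density on $M$ satisfy the
Jacobian inequality. Then the following hold.
\begin{itemize}
\item[(a)] $M$ has a Riemannian metric whose universal cover is the Riemannian
product of some $\R^k$ and a compact manifold.
In particular, $\pi_1(M)$ is virtually abelian.
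\item[(b)] $M$ has a flat metric or a metric of positive scalar curvature.
\item[(c)] $M$ has a Morse function with at most $(Cn)^{n/2}$ critical points,
where $C$ is an absolute constant. In particular, the sum of the Betti numbers
of $M$ over any field is at most $(Cn)^{n/2}$.
\end{itemize}
\end{thm}

Parts (a) and (b) follow from the next theorem.

\begin{thm}[Calabi--Yau theorem for costs]\label{thm:CY}
Let $c$ be a tame cost with non-negative cross-curvature, and let $\nu$ be any
reference density. There is a dual admissible $\psi$, unique up to an additive
constant, such that the volume density of the metric $g=W^*[\psi]$ is a constant
multiple of $\nu$.

If $(c,\nu)$ satisfies the Jacobian inequality, then there is a smooth $1$-form $h$
for which $g$ satisfies
\begin{align}
 \Ric(V,V)+(\nabla_Vh)(V)&\ \geq\ h(V)^2/n\qquad(V\in TM),\label{eq:ric}\\
 \scal+2\dv h-|h|^2&\ \geq\ 0.\label{eq:scal}
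\end{align}
If equality holds everywhere in \eqref{eq:scal}, then $g$ is flat.
\end{thm}

\begin{rem}
The metric $W^*[0]$ that the cost induces on the diagonal need not have curvature
of any sign. For example, the quadratic cost on a flat torus, renormalized to vanish
along the graph of a gradient map, induces an arbitrary metric of the form $I+D^2\psi$.
\end{rem}

\section{Application to directional statistics}\label{sec:appl}

\subsection{Sample spaces with a log-concave gradient model}

The \textit{gradient model} of $(c,\nu)$ is the family of densities $J_\phi$.
Assume the Jacobian inequality. Then the admissible potentials form a convex set,
and each of their gradient maps is a diffeomorphism (Lemma~\ref{lem:diffeo}).
If $U$ has law $\nu$, then $G_\phi^{-1}(U)$ is an exact sample from $J_\phi$.
The log-likelihood $\sum_i\log J_\phi(x_i)$ is concave in $\phi$ for all data.
Accordingly, we say that $M$ \textit{has a log-concave gradient model} if it
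satisfies the hypothesis of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:low}
A closed manifold of dimension at most three has a log-concave gradient model
if and only if it admits a metric of non-negative sectional curvature.
\end{cor}

\begin{cor}\label{cor:none}
The following manifolds have no log-concave gradient model:
\begin{itemize}
\item[(i)] a smooth manifold homeomorphic to $S^n$, for each $n\geq9$ congruent to
$1$ or $2$ modulo $8$, namely any homotopy sphere with non-zero $\alpha$-invariant;
\item[(ii)] the K3 surface, and every aspherical manifold without a flat metric;
\item[(iii)] connected sums of sufficiently many copies of $S^2\times S^{n-2}$, $n\geq4$.
\end{itemize}
\end{cor}

Corollary~\ref{cor:none} follows at once from Theorem~\ref{thm:main}, since the
spheres in (i) and the K3 surface have no metric of positive scalar curvature
\citep{hitchin,lich}. The manifolds in (iii) do admit positive Ricci curvature
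\citep{shayang}, so part (c) is not a consequence of \eqref{eq:ric} and \eqref{eq:scal}.

\subsection{Examples}

\begin{exmp}[Hyperbolic manifolds]\label{ex:hyp}
Let $M$ have a metric $g_0$ of curvature $-1$, and let $c=\log\cosh d$
\citep[cf.][]{leeli}. The Hessian of $c$ is $g_0-p\otimes p$, which is smooth and
concave in $p$. The set $\Omega_x$ is the Dirichlet polyhedron in the Klein model,
which is convex. Thus $c$ is tame, its cross-curvature is non-negative, and its
admissible potentials form a convex set. By Theorem~\ref{thm:main}(a), no change of the
reference density or of the tame cost yields the Jacobian inequality.
\end{exmp}

The freedom to choose the cost does give further examples.
Those below arise as small perturbations of a cost on the base.

\begin{thm}[Projective bundles]\label{thm:bundle}
Let $m,k\geq3$, and let $M$ be the bundle of lines in any real vector bundle of rank
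$k+1$ over $\R P^m$. Then $M$ has a log-concave gradient model.
\end{thm}

\section{Proofs}\label{sec:proof}

\subsection{Proofs of Lemmas~\ref{lem:riem} and~\ref{lem:pointwise}}

\begin{proof}[Proof of Lemma~\ref{lem:riem}]
Let $\cR$ be the complement of the cut locus. Semiconcavity and (C1) are standard,
and (C2) follows from Proposition~2.5 of \citet{cms}.

For (C3), let $Y_0(t),Y_1(t)$ be the Jacobi matrices along $\exp_y(tq)$ in a parallel
frame, with $Y_0(0)=Y_1'(0)=I$ and $Y_0'(0)=Y_1(0)=0$.
The Hessian of the cost at $(y,tq)$ is $tY_1^{-1}Y_0(t)$, and constancy of the Wronskian
gives $(Y_1^{-1}Y_0)'=-Y_1^{-1}Y_1^{-\top}$.
Take $\Lambda$ so large that $0<N\leq I$, and put $F=\Lambda Y_1(1)-Y_0(1)$.
The matrices $F^{-1}Y_1(1)=N$ and $F^{-1}Y_0(1)=\Lambda N-I$ are bounded on $\Omega^*$,
and $(Y_0(1),Y_1(1))$ has rank $n$ everywhere.
Hence $F$ is invertible on $\overline{\Omega^*}$, and $N$ extends smoothly. Finally
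$\dot N=\Lambda N^2-N-F^{-1}F^{-\top}$, which is negative definite on $\ker N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pointwise}]
The conditions are sufficient by \eqref{eq:J}, since $\log\det$ is increasing and
concave. This is the argument of \citet{sei}.

For the converse, we first realize any $p\in\Omega_x$ and $W>0$ as $d\phi(x)$ and
$W[\phi](x)$ with $\phi$ a $c$-convex function smooth near $x$.
Take a quadratic polynomial $\varphi$ with these data. If $U$ is a small coordinate
ball about $x$, then for each $z\in U$ the function $\varphi+c(\cdot,G_\varphi(z))$
is convex on $U$ and critical at $z$. Thus
\[
 \phi=\sup_{z\in U}\{\varphi(z)+c(z,G_\varphi(z))-c(\cdot,G_\varphi(z))\}
\]
agrees with $\varphi$ on $U$, as required.

Apply the Jacobian inequality to the data $(p_0,W)$ and $(p_1,W)$.
It shows that $p_t=(1-t)p_0+tp_1$ lies in $\Omega_x$ and that
\[
 \sigma(x,p_t)\det(W+\Delta)\geq\sigma(x,p_0)^{1-t}\sigma(x,p_1)^t\det W,
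\]
where $\Delta=A(x,p_t)-(1-t)A(x,p_0)-tA(x,p_1)$.
Take $W=aI$. Letting $a\to\infty$ proves that $\log\sigma$ is concave.
Since $\det(aI+\Delta)\neq0$ for every $a>0$, we also have $\Delta\geq0$.
\end{proof}

\begin{lem}\label{lem:diffeo}
If $\psi$ is dual admissible, then $G^*_\psi$ is a diffeomorphism, and each $y$
minimizes $\psi+c(G^*_\psi(y),\cdot)$. If the sets $\Omega_x$ are convex,
the corresponding statements hold for admissible functions.
\end{lem}

\begin{proof}
The map $G^*_\psi$ is a local diffeomorphism, hence a covering.
It is homotopic to the identity through the maps $G^*_{t\psi}$, so it is a
diffeomorphism. Given $x$, let $y$ minimize $\psi+c(x,\cdot)$.
Then $(x,y)\in\cR$ by (C2), and so $x=G^*_\psi(y)$.
Injectivity gives the second assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:CY}: existence}

Put $\nu_0=(\det B(y,0))^{1/2}$ and $\nu_t=\nu_0^{1-t}\nu^t$.
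For $t\in[0,1]$ we seek a dual admissible $\psi$ and a constant $\tau$ with
\begin{equation}\label{eq:MA}
 \log\det g=2\log\nu_t+\tau,\qquad g=D^2\psi+B(y,d\psi).
\end{equation}
We work in finitely many fixed relatively compact charts.
In this subsection, $C\geq1$ denotes constants that depend only on $c$, $\nu$ and
fixed auxiliary choices. In each chart, (C3) gives
\[
 B=B_0-N^{-1},
\]
where $B_0$ is smooth and is the sum of $\Lambda g_0$ and a term linear in $q$.
A subscript $\zeta=(\zeta_y,\zeta_q)$ denotes the derivative along this constant
vector in $(y,q)$-space.

The cross-curvature controls $B_{\zeta\zeta}$ only when $\zeta_y=0$.
The key step extends this control to nearly vertical $\zeta$, uniformly up to
conjugate points.

\begin{lem}\label{lem:key}
There are $\kappa,s_0>0$ such that $B-\dot B\geq\kappa N^{-2}$ on $\Omega^*$, and
such that the following holds on $\Omega^*$.
If $0<s\leq s_0$, $|\zeta_y|\leq s$ and $|\zeta_q|\leq1$, then
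\begin{equation}\label{eq:key}
 B_{\zeta\zeta}\leq CsN^{-2}-N^{-1}N_\zeta R_sN_\zeta N^{-1},
 \qquad R_s=N^{-1}-(N+\kappa sI)^{-1}.
\end{equation}
\end{lem}

\begin{proof}
Concavity along rays gives $B-\dot B\geq B(y,0)>0$. The matrix
\[
 Q=N(B-\dot B)N=\Lambda Ng_0N-N-\dot N
\]
is continuous on $\overline{\Omega^*}$, and $Q\geq NB(y,0)N$ there.
If $Q(v,v)=0$, then $Nv=0$ and $\dot N(v,v)=0$, so $v=0$ by (C3).
By compactness $Q\geq3\kappa I$ for some $\kappa>0$.
This proves the first assertion, and also gives $-\dot N\geq3\kappa I-CN$.

Let a prime denote evaluation at $(y,(1-s)q)$. For small $s$, Taylor's formula gives
\[
 N'\geq(1-Cs)(N+2\kappa sI).
\]
Put $\eta=(0,\zeta_q)$. For every $\zeta$ we have
\begin{equation}\label{eq:Bzz}
 B_{\zeta\zeta}=(B_0)_{\zeta\zeta}
 +N^{-1}(N_{\zeta\zeta}-2N_\zeta N^{-1}N_\zeta)N^{-1}.
\end{equation}
Since $(B_0)_{\eta\eta}=0$, the inequality $B'_{\eta\eta}\leq0$ implies
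\[
 (1-Cs)N'_{\eta\eta}\leq2N'_\eta(N+2\kappa sI)^{-1}N'_\eta .
\]
Here $N'_\eta=N_\zeta+O(s)$ and $N'_{\eta\eta}=N_{\zeta\zeta}+O(s)$.
For positive definite $P_1,P_2$ and vectors $v_1,v_2$,
\[
 \langle(P_1+P_2)^{-1}(v_1+v_2),v_1+v_2\rangle
 \leq\langle P_1^{-1}v_1,v_1\rangle+\langle P_2^{-1}v_2,v_2\rangle .
\]
With $P_1=N+\kappa sI$ and $P_2=\kappa sI$, this yields
\[
 N_{\zeta\zeta}\leq2N_\zeta(N+\kappa sI)^{-1}N_\zeta+CsI.
\]
Insert this in \eqref{eq:Bzz}, and use $(B_0)_{\zeta\zeta}=O(s)$,
$I\leq CN^{-2}$ and $R_s>0$.
\end{proof}

\begin{lem}[Second derivative estimate]\label{lem:C2}
Every dual admissible solution of \eqref{eq:MA} satisfies $|\tau|+|D^2\psi|\leq C$.
\end{lem}

\begin{proof}
We use a test function of the type found in \citet{yau} and \citet{tw}.
Evaluating \eqref{eq:MA} at the extrema of $\psi$ bounds $\tau$.
Since $\Omega^*$ is bounded, $|d\psi|\leq C$.
Normalize $\max\psi=0$, so that $-C\leq\psi\leq0$. Also $D^2\psi\geq-B\geq-CI$.

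Fix finitely many vector fields $V_j$ that span every tangent space.
The lower bound on $D^2\psi$ gives $|D^2\psi|\leq C(1+\max_j(V_j^2\psi)_+)$.
Let $\chi=e^{-\lambda\psi}$, with $\lambda$ chosen below, and maximize
$e^\chi V_j^2\psi$ over $j$ and over $M$.
It suffices to bound $w=V_j^2\psi$ at the maximum point.
We may assume that $w$ exceeds a constant depending on $\lambda$.
Then $|V_j|\geq1/C$ at that point, because $w\leq C|V_j|^2(1+w)+C$.
So the point lies in one of finitely many fixed charts in which $V_j=\partial_1$.
There $w=\psi_{11}$, and $|D^2\psi|\leq Cw$ at the point.

Put
\[
 L=g^{ij}\bigl(\partial_i\partial_j+\partial_{q_k}B_{ij}\,\partial_k\bigr),
 \qquad \cT=\tr(g^{-1}N^{-2}),\qquad |v|_g^2=g^{ij}v_iv_j .
\]
We have $\tr g^{-1}\leq C\cT$, and hence $1\leq C\cT$ because $\det g\leq C$.
By Lemma~\ref{lem:key},
\begin{equation}\label{eq:Lpsi}
 L\psi=n-\tr g^{-1}(B-\dot B)\leq n-\kappa\cT .
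\end{equation}
Let $\zeta=(e_1,D^2\psi\,e_1)$ and $s=a/w$, where $1\leq a\leq s_0w$.
Differentiating \eqref{eq:MA} twice gives
\[
 Lw=I_1-\tr(g^{-1}B_{\zeta\zeta})+2\partial_1^2\log\nu_t,
 \qquad I_1=\tr\bigl[(g^{-1}\partial_1g)^2\bigr].
\]
Applying \eqref{eq:key} to $\zeta/(Cw)$, we obtain
\begin{equation}\label{eq:Lw}
 Lw\geq I_1+I_2-Caw\cT,\qquad
 I_2=\tr(g^{-1}N^{-1}N_\zeta R_sN_\zeta N^{-1}).
\end{equation}

The covector $dw$ is the first column of
$\partial_1g-N^{-1}N_\zeta N^{-1}-(B_0)_\zeta$.
Since $N^{-1}R_s^{-1}N^{-1}=N^{-1}+(\kappa s)^{-1}I$, the three terms satisfy
\begin{align*}
 |\partial_1g\,e_1|_g^2&\leq g_{11}I_1,\\
 |N^{-1}N_\zeta N^{-1}e_1|_g^2&\leq\bigl((N^{-1})_{11}+w/(\kappa a)\bigr)I_2,\\
 |(B_0)_\zeta e_1|_g^2&\leq(w/a)\cdot Caw\cT .
\end{align*}
Moreover $g_{11}+(N^{-1})_{11}=w+(B_0)_{11}\leq w+Cw/a$.
The Cauchy--Schwarz inequality therefore gives
\[
 |dw|_g^2\leq w(1+C/a)(I_1+I_2+Caw\cT).
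\]
Together with \eqref{eq:Lw}, this shows that
\[
 L\log w\geq-\frac{C_1}{a}|d\log w|_g^2-C_1a\cT,
\]
where $C_1\geq1$ does not depend on $a$ or $\lambda$.

Put $b=\lambda\chi\geq\lambda$. At the maximum point, $d\log w=b\,d\psi$ and
$L(\log w+\chi)\leq0$. By \eqref{eq:Lpsi},
\[
 0\geq(\kappa b-C_1a)\cT-nb+\Bigl(\lambda b-\frac{C_1b^2}{a}\Bigr)|d\psi|_g^2 .
\]
Choose $\lambda=2C_1^2/\kappa$ and $a=\kappa b/(2C_1)$.
Then $1\leq a\leq s_0w$ for large $w$, the last term vanishes, and $\cT\leq2n/\kappa$.
Hence $g^{-1}$ is bounded at this point. So is $g$, because $\det g\leq C$, and then
the bound on $\cT$ bounds $N^{-1}$.
Thus $w=g_{11}+(N^{-1})_{11}-(B_0)_{11}\leq C$.
\end{proof}

We now apply the continuity method. For a solution $\psi$ and $x=G^*_\psi(y)$,
Lemmas~\ref{lem:diffeo} and~\ref{lem:C2} give, for $z$ in a coordinate ball of fixed
radius about $y$,
\[
 c(x,z)\geq c(x,y)-d\psi(y)\cdot(z-y)-C|z-y|^2 .
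\]
This inequality passes to limits. By (C2), all pairs $(G^*_\psi(y),y)$ therefore
lie in one compact subset of $\cR$.
Hence $(y,d\psi)$ stays in a compact subset of $\Omega^*$, and $I/C\leq g\leq CI$.
Equation \eqref{eq:MA} is then uniformly elliptic and concave in $D^2\psi$.
The Evans--Krylov and Schauder estimates \citep[Chapters 17 and 6]{gt} bound all
derivatives of $\psi$. So the set of $t$ for which \eqref{eq:MA} is solvable is closed.

This set contains $0$. The linearized operator is $(u,\tau')\mapsto Lu-\tau'$.
On pairs with $\int u\,\nu=0$ it has index zero in H\"older spaces, and it is injective
by the strong maximum principle. Thus the set is also open, and it contains $1$.

For uniqueness, compare two solutions at the extrema of their difference.
This shows that the constants $\tau$ agree. Near a maximum point the difference solves
a linear elliptic equation without zeroth-order term, so it is constant.

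\subsection{Proof of Theorem~\ref{thm:CY}: curvature}

We use the dual connections of \citet{eguchi}.
Their relation with the cross-curvature was found by \citet{wongyang}.
We derive the formulas that we need.

Replace $c(x,y)$ by $c(G^*_\psi(x),y)$. This only reparametrizes the first variable.
Near the diagonal put $H_{ij}=-c_{i\bar j}$.
Differentiating $\partial_j\psi(y)+c_{\bar j}(y,y)=0$ shows that $H(y,y)=g(y)$.
For fixed $x$, the symbols
\[
 \Gamma^m_{kl}(x,y)=H^{ma}\,\partial_{y^l}H_{ak}
\]
define the flat connection in $y$ whose affine coordinates are $p=-d_xc$.
By \eqref{eq:S},
\begin{equation}\label{eq:dGamma}
 \partial_{x^j}\Gamma^m_{kl}=H^{mi}S_{ijkl}.
\end{equation}
Let $\nabla^*$ be the torsion-free connection with symbols $\Gamma^m_{kl}(y,y)$.
The tensor $(\nabla^*_lg)_{ik}=-c_{il\bar k}+c_{k\bar i\bar l}$ is symmetric in $(i,l)$
as well as in $(i,k)$. Hence $\nabla^*=\nabla+K$, where $\nabla$ is the Levi-Civita
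connection of $g$ and $K=-\frac12\nabla^*g$ is totally symmetric.
Write $K_V$ for the endomorphism $K(V,\cdot)$, and define $h(V)=\tr K_V$.

In the curvature $R^*$ of $\nabla^*$, the terms without $x$-derivatives of $\Gamma$
cancel by flatness. So \eqref{eq:dGamma} gives
\[
 \langle R^*(U,V)Z,T\rangle=S(T,U;Z,V)-S(T,V;Z,U).
\]
On the other hand, the skew-symmetric part of $R^*(U,V)$ is $R(U,V)+[K_U,K_V]$,
where $R$ is the curvature of $g$. Therefore
\begin{align}
 \langle R(U,V)V,U\rangle
 ={}&\tfrac12S(U,U;V,V)+\tfrac12S(V,V;U,U)-S(U,V;U,V)\notag\\
 &+|K_UV|^2-\langle K_UU,K_VV\rangle.\label{eq:sec}
\end{align}

Next let $\ell(x,y)=\log\nu(y)-\log\det H(x,y)$, which is $\log\sigma$.
Let $-P$ be its Hessian in $y$ for the flat connection.
By Lemma~\ref{lem:pointwise}, $P\geq0$. We have
\[
 \partial_{y^k}\ell=\partial_k\log\nu-\Gamma^m_{mk}(x,y).
\]
Since $\nu$ is proportional to $\sqrt{\det g}$, this equals $-h_k$ on the diagonal.
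This is the only use of \eqref{eq:MA}.
Differentiate along the diagonal and use \eqref{eq:dGamma}.
In an orthonormal frame $(e_i)$ we get
\begin{equation}\label{eq:dh}
 (\nabla_Vh)(V)-h(K_VV)=(\nabla^*_Vh)(V)=P(V,V)+\sum_iS(e_i,V;e_i,V).
\end{equation}
Sum \eqref{eq:sec} over $U=e_i$ and add \eqref{eq:dh}.
The terms of unknown sign cancel:
\[
 \Ric(V,V)+(\nabla_Vh)(V)
 =\tfrac12\sum_i\bigl[S(e_i,e_i;V,V)+S(V,V;e_i,e_i)\bigr]+P(V,V)+|K_V|^2 .
\]
Since $|K_V|^2\geq(\tr K_V)^2/n$, this proves \eqref{eq:ric}.

Put $s_1=\sum S(e_i,e_i;e_j,e_j)$ and $s_2=\sum S(e_i,e_j;e_i,e_j)$.
The traces of \eqref{eq:sec} and \eqref{eq:dh} are
\[
 \scal=s_1-s_2+|K|^2-|h|^2,\qquad \dv h=|h|^2+\tr P+s_2 .
\]
Thus
\[
 \scal+2\dv h-|h|^2=s_1+s_2+2\tr P+|K|^2 .
\]
For independent standard Gaussian vectors $\xi,\eta$ we have
$s_1=\E S(\xi,\xi;\eta,\eta)\geq0$ and $s_1+2s_2=\E S(\xi,\xi;\xi,\xi)\geq0$.
The right-hand side is therefore at least $s_1/2+|K|^2$, which proves \eqref{eq:scal}.
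If equality holds everywhere, then $K=0$ and $s_1=0$.
The latter forces $S(\xi,\xi;\eta,\eta)=0$ for all $\xi,\eta$, so $S=0$ on the diagonal
by polarization. Then $g$ is flat by \eqref{eq:sec}.
This completes the proof of Theorem~\ref{thm:CY}.

\subsection{Proofs of Theorem~\ref{thm:main}(a), (b) and Corollary~\ref{cor:low}}

Theorem~2 of \citet{kww} states the following. If a complete manifold has a complete
$C^1$ vector field $X$ with $\Ric+\frac12\mathrm{Lie}_Xg-\frac1mX\otimes X\geq0$ for some
$m>0$, then it is isometric to $\R^k\times M'$, where $M'$ contains no line.
By \eqref{eq:ric} this applies to the universal cover of $(M,g)$, with $m=n$.
We conclude as in \citet{cg}. Deck transformations preserve the splitting.
If $M'$ were non-compact, translates of a ray would converge to a line in $M'$.
So $M'$ is compact, and Bieberbach's theorem shows that $\pi_1(M)$ is virtually abelian.
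This proves (a).

For (b), assume that $g$ is not flat, and let $F$ be the left-hand side of
\eqref{eq:scal}. Then $F\geq0$ and $F\not\equiv0$.
Completing the square as in \citet{gs}, we find for smooth $u>0$ that
\[
 \int_M\bigl(4|du|^2+\scal\,u^2\bigr)=\int_M\bigl(|2du+uh|^2+Fu^2\bigr)>0 .
\]
If $n=2$, the choice $u=1$ shows that the Euler characteristic is positive.
If $n\geq3$, let $u$ be the first eigenfunction of $-\frac{4(n-1)}{n-2}\Delta+\scal$.
Its eigenvalue is positive by this inequality, so $u^{4/(n-2)}g$ has positive scalar
curvature. This proves (b).

\begin{proof}[Proof of Corollary~\ref{cor:low}]
Each of the two properties implies the conclusion of Theorem~\ref{thm:main}(a).
For the second one this is the theorem of \citet{cg}.
For $n\leq3$, that conclusion makes $M$ a quotient of $\R^n$, $S^2$, $\R\times S^2$ or
$S^3$ by a group $\Gamma$ of isometries of the standard metric.
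Indeed, if $\dim M'=2$, uniformization gives a round metric on $M'$ invariant under its
isometry group. If $\dim M'=3$, we use Perelman's theorem that closed $3$-manifolds with
finite fundamental group are spherical \citep{mt}.

Conversely, such a quotient has non-negative curvature. Take $c=d^2/2$ and the uniform
density. The concavity of $A$ and $\log\sigma$ follows from Lemmas~9 and~11 of \citet{sei}.
The set $\Omega_x$ is the part of the convex injectivity domain of the cover in which
\[
 d(\tilde x,\exp_{\tilde x}p)^2-d(\gamma\tilde x,\exp_{\tilde x}p)^2<0
 \qquad\text{for all }\gamma\in\Gamma\setminus\{1\}.
\]
These functions are convex in $p$ by Lemma~7 of \citet{sei}.
Hence $\Omega_x$ is convex, and Lemma~\ref{lem:pointwise} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(c)}

This proof does not use (C3). In this subsection $C$ denotes absolute constants.

By (C2) and Alexandrov's theorem, every slice of the complement of $\cR$ has measure zero.
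Let $y$ be random with law $\nu$, and put $p(x)=-d_xc(x,y)$.
Then $p(x)$ has the log-concave density $\sigma(x,\cdot)$.
By dominated convergence, $x\mapsto p(x)$ is continuous into $L^1(\nu)$ in each chart.
Put $\mu(x)=\sup\sigma(x,\cdot)<\infty$.
We give $T_x^*M$ the inner product for which $p(x)$ has identity covariance.
It depends continuously on $x$.

\begin{lem}[Random potentials]\label{lem:random}
For every $\varepsilon>0$ there is a random admissible function $\phi$, jointly
distributed with $y$ and with admissible mean, such that for every $x$:
$\E|d\phi(x)-p(x)|\leq\varepsilon$, and $d\phi(x)$ has a density bounded by $2\mu(x)$.
It takes values in a bounded subset of a finite-dimensional space of smooth functions.
\end{lem}

\begin{proof}
Partition $M$ into finitely many small sets $Y_j$ of positive measure, and put
$v_j(x)=-\E[c(x,y)\mid y\in Y_j]$. Then $v_j$ is $C^1$, and $dv_j(x)\in\Omega_x$ by
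convexity. The function $-c(\cdot,y)$ is semiconvex and is smooth off a closed null set.
So its distributional Hessian is at least $-A(x,p(x))$.
By Jensen's inequality, $D^2v_j+A(x,dv_j)\geq0$ in the sense of distributions.
Concavity of $A$ then gives $W[(1-\delta)v_j]\geq\delta A(x,0)>0$ for $0<\delta<1$.
Mollify $(1-\delta)v_j$ in charts and glue by a partition of unity.
The errors in this inequality tend to zero uniformly, since the mollifications
converge in $C^1$. Thus there are admissible functions $\tilde v_j$ arbitrarily
$C^1$-close to $v_j$.

Let $v=\tilde v_j$ on the event $y\in Y_j$. As the mesh tends to zero, the conditional
expectations converge to the identity uniformly on compact subsets of $L^1(\nu)$.
So $\varepsilon'=\sup_x\E|dv(x)-p(x)|$ can be made arbitrarily small.

Embed $M$ in a Euclidean space. Let $\gamma$ be the restriction to $M$ of an independent
random linear function whose coefficients have a smooth density supported in a small ball.
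Then $\gamma$ is admissible, and $d\gamma(x)$ has a density that is Lipschitz,
uniformly in $x$. Put $\phi=(1-t)v+t\gamma$, which is admissible by convexity, as is its mean.
First fix $t>0$ small, with $(1-t)^{-n}\leq3/2$.
The density of $(1-t)p(x)+t\,d\gamma(x)$ is at most $3\mu(x)/2$.
It differs from the density of $d\phi(x)$ by at most $\varepsilon'$ times the Lipschitz
constant of the density of $t\,d\gamma(x)$.
Since $\mu(x)\geq\sigma(x,0)>0$, it remains to take $\varepsilon'$ small.
\end{proof}

One-dimensional marginals of log-concave laws are log-concave.
Hence there is an absolute constant $a\in(0,1/4]$ such that
$Z=p(x)-\E p(x)$ satisfies $\E e^{a\langle Z,e\rangle}\leq3/2$ and
$\E|\langle Z,e\rangle|\geq8a$ for all unit vectors $e$.
Put
\[
 \bar\phi=\E\phi,\qquad u=\phi-\bar\phi,\qquad \bar p=d\bar\phi,\qquad \bar W=W[\bar\phi].
\]
Since $\Omega$ is bounded, we can fix $\varepsilon$ so small that, at every $x$,
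\begin{equation}\label{eq:moments}
 |\bar p-\E p|\leq a,\qquad \E e^{a\langle du,e\rangle}\leq2,\qquad
 \E|\langle du,e\rangle|\geq4a .
\end{equation}
Define the linearization of $W$ and its remainder by
\[
 \cL v=D^2v+\partial_pA(x,\bar p)\cdot dv,\qquad
 D(q)=A(x,\bar p)+\partial_pA(x,\bar p)\cdot q-A(x,\bar p+q).
\]
Then $D$ is convex, $D\geq0$, $D(0)=0$, and
\begin{equation}\label{eq:lin}
 W[\bar\phi+v]=\bar W+\cL v-D(dv).
\end{equation}
Put $\Pi[v]=2\bar W+\cL v$. If $\bar\phi+v$ is admissible, then \eqref{eq:lin} gives
\begin{equation}\label{eq:Pi}
 -\Pi[v]\leq\cL v\leq\Pi[v].
\end{equation}

\begin{lem}\label{lem:mass}
If $\bar\phi+v$ is admissible and $R\geq1$, then
\[
 \int_{\{|dv|\leq R\}}\mu\,\det\Pi[v]\,dx\leq(16R/a)^n .
\]
\end{lem}

\begin{proof}
Let $Z$ be a centred random vector with $\E|\langle Z,e\rangle|\geq2r$ for all unit $e$.
The compact convex set $\{\E[\theta Z]:0\leq\theta\leq1\}$, where $\theta$ is random,
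has support function $\E\langle Z,e\rangle_+\geq r$. So it contains the ball of radius $r$.
Let $F\geq0$ be convex on an open convex set that contains the values of $Z$.
By Jensen's inequality, $F$ is defined on this ball and is at most $F(0)+\E F(Z)$ there.

We apply this twice. Taking expectations in \eqref{eq:lin} with $v=u$ gives
$\E D(du)\leq\bar W$. Hence $D(q)\leq\bar W$ for $|q|\leq2a$, and so
$D(q)\leq\bar W/2$ for $|q|\leq a$.

Next, integrating $\sqrt{\sigma(p)\sigma(p')}\leq\sigma((p+p')/2)$ in $p$ and taking the
supremum over $p'$ gives $\E\sqrt{\mu/\sigma(p)}\leq2^n$.
Thus the convex function $\log(\mu/\sigma)$ has mean at most $n\log4$, and its value at
$\E p$ obeys the same bound. Hence $\sigma\geq16^{-n}\mu$ within distance $4a$ of $\E p$,
and in particular within distance $a$ of $\bar p$.

Now let $\theta=a/R\leq1/4$. Where $|dv|\leq R$, \eqref{eq:lin} gives
$W[\bar\phi+\theta v]\geq\bar W/2+\theta\cL v\geq\theta\Pi[v]$. There we have
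\[
 J_{\bar\phi+\theta v}\geq(\theta/16)^n\mu\det\Pi[v].
\]
The left-hand side is positive on $M$ and has integral $1$ by Lemma~\ref{lem:diffeo}.
\end{proof}

Let $u_1,\dots,u_{3n}$ be independent copies of $u$, and let $f=\sum u_i$.
By Sard's theorem, the terms $\gamma$ make $f$ almost surely a Morse function.
At its critical points $\cL f$ is its Hessian.
As in the Kac--Rice formula, the number of critical points is therefore
\[
 \#(f)=\lim_{r\to0}\int_M\frac{1\{|df|\leq r\}}{\omega_r(x)}\,|\det\cL f|\,dx,
\]
where $\omega_r(x)$ is the coordinate volume of the ball of radius $r$ in $T_x^*M$.

For a set $I$ of $n$ indices put $u_I=\frac1n\sum_{i\in I}u_i$.
Then $\bar\phi+u_I$ is admissible.
Expand $\det\sum_i\Pi[u_i]$ into mixed discriminants.
Each term is non-negative and involves at most $n$ indices. With \eqref{eq:Pi}, this gives
\begin{equation}\label{eq:mixed}
 |\det\cL f|\leq\det\sum_i\Pi[u_i]\leq n^n\sum_{|I|=n}\det\Pi[u_I].
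\end{equation}
Fix $I$ and $x$, and write $df=n\,du_I+U+U'$, where $U$ and $U'$ are each sums of $n$ of
the remaining $du_i$. We use the following consequence of the sharp Young inequality
\citep{bc}. If $k$ independent random vectors in $\R^n$ have densities at most $\rho$,
then their sum has density at most $(e/k)^{n/2}\rho$.
So $U$ and $U'$ have densities at most $2(e/n)^{n/2}\mu(x)$.
By \eqref{eq:moments} and a $1/2$-net of the unit sphere with at most $5^n$ points,
\[
 \Pr(|U|\geq t)\leq10^ne^{-at/2}.
\]
If $|df|\leq r\leq1$, then one of $U,U'$ has norm at least $(n|du_I|-1)/2$.
Use the tail bound for that one and the density bound for the other. We get
\[
 \Pr(|df|\leq r\mid u_I)\leq C^nn^{-n/2}\mu(x)\,\omega_r(x)\,e^{-an|du_I|/4}.
\]
Now apply Fatou's lemma and \eqref{eq:mixed}, and use Lemma~\ref{lem:mass} on each set
$\{k-1\leq|du_I|<k\}$. The result is
\[
 \E\,\#(f)\leq\binom{3n}{n}C^nn^{n/2}\sum_{k\geq1}
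 \Bigl(\frac{16k}{a}e^{-a(k-1)/4}\Bigr)^n\leq(Cn)^{n/2}.
\]
Some realization of $f$ is a Morse function obeying this bound.
The Morse inequalities complete the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:bundle}}

Let $f(\alpha)=2-2\cos(\alpha/2)$. For the cost $f(d)$ on the unit sphere $S^j$, with $d<\pi$,
we have $|p|=\sin(d/2)$. The Hessian has eigenvalues $f''(d)$ and $f'(d)\cot d$.
With $w(p)=(1-|p|^2)^{1/2}$, this gives
\begin{equation}\label{eq:model}
 f=2-2w,\qquad
 A_j(p)(\xi,\xi)=\frac12\Bigl(w|\xi|^2-\frac{|p\wedge\xi|^2}{w}\Bigr),\qquad
 \sigma\propto w^{j-2}.
\end{equation}
The function $w$ has negative definite Hessian, and $|p\wedge\xi|^2/w$ is convex.
So $A_j(\xi,\xi)$ has negative definite Hessian for $\xi\neq0$, and
$A_j-\dot A_j\geq A_j(0)>0$, where the dot is again the radial derivative.

\textit{The cost.}
Give the vector bundle a metric and a metric connection.
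Let $\tilde M$ be the unit sphere bundle of its pull-back to $S^m$.
Then $M=\tilde M/\Gamma$, where $\Gamma$ consists of the four maps $(b,e)\mapsto(\pm b,\pm e)$.
For $x=(b,e)$ and $y=(b',e')$, let $\alpha=d(b,b')<\pi$.
Let $\beta$ be the angle between $e'$ and the parallel transport of $e$ along the shortest
geodesic. On $\cD=\{\alpha,\beta\leq3\pi/4\}$ put
\[
 \tilde c=f(\alpha)+\varepsilon\,\omega f(\beta),\qquad\omega=1-\delta f(\alpha).
\]
Here $\delta>0$ is small, and $\varepsilon>0$ is small depending on $\delta$.
Define $c$ on $M\times M$ by minimizing $\tilde c$ over the lifts in $\cD$.
A minimizing lift has $\beta\leq\pi/2$ and $\alpha\leq\pi/2+O(\varepsilon)$.
Thus $c$ is symmetric and is locally a minimum of finitely many smooth functions.
Let $\cR$ be the set of pairs whose minimizing lift is unique up to $\Gamma$.
Let $\nu$ be the normalized product of the volumes of the base and the fibre.

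\textit{The density.}
In a local orthogonal trivialization write $-d_x\tilde c=(p,\varepsilon r)$.
The map $y\mapsto(p,r)$ is smooth in $\varepsilon$. At $\varepsilon=0$ it is an embedding of
$\cD_x$, with $|p|=\sin(\alpha/2)$ and $|r|=\omega\sin(\beta/2)$.
So it is an embedding for small $\varepsilon$.
At $\varepsilon=0$ the density of $\nu$ in this chart is proportional to
$w(p)^{m-2}\omega^{-k}w(r/\omega)^{k-2}$.
Since $m,k\geq3$, its logarithm has negative definite Hessian when $\delta=0$.
This persists for small $\delta$ and $\varepsilon$.

\textit{The cross-curvature.}
Split $\xi=(\xi_b,\xi_e)$ into base and fibre parts.
Since $-d_bf(\alpha)=p+\varepsilon\,d_b(\omega f(\beta))$, we have the $C^2$ expansion
\[
 A(\xi,\xi)=A_m(p)(\xi_b,\xi_b)+\varepsilon\Phi(p,r)+O(\varepsilon^2).
\]
Here $\Phi$ is the second derivative of $\omega f(\beta)$ along a curve $x_t$ with velocity
$\xi$ and acceleration $(\partial_pA_m(\xi_b,\xi_b),0)$.
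Let $\xi$ and $\eta=(\eta_p,\eta_r)$ be unit vectors.
The second $\eta$-derivative of the leading term is negative unless $\xi_b=0$ or $\eta_p=0$,
and it is zero in those cases. By compactness, it suffices to show that
$\Phi_{\eta\eta}<0$ in those cases.

If $\xi_b=0$, then $\Phi=\omega A_k(r/\omega)(\xi_e,\xi_e)$. Hence
\[
 \Phi_{\eta\eta}=\bigl[\omega^{-1}(A_k)_{\zeta\zeta}
 +\omega_{\eta\eta}(A_k-\dot A_k)\bigr](\xi_e,\xi_e),
 \qquad\zeta=\eta_r-\frac{\omega_\eta}{\omega}r .
\]
Both terms are non-positive. The second is negative if $\eta_p\neq0$, and otherwise
the first is negative.

If $\xi_b\neq0$ and $\eta_p=0$, we regard $p$ as fixed. Up to terms linear in $r$,
\[
 \Phi=-\delta\,(A_m-\dot A_m)(\xi_b,\xi_b)\,\bigl(2-2w(r/\omega)\bigr)
 +\omega A_k(r/\omega)(z,z),
\]
where $z$ is the velocity of the transport of $e_t$ to the fibre over $b'$.
The vector $z$ does not depend on $r$.
The first term has negative definite Hessian in $r$, and the second is concave.
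Thus $\tilde c$ has positive cross-curvature on $\cD$ for small $\varepsilon$.

\textit{The domains.}
We show that $\Omega_x$ is convex.
Move $y$ horizontally over a geodesic issuing from $b$. Then $\beta$ is constant.
If $\gamma$ reverses $b$, the difference $\tilde c(x,y)-\tilde c(\gamma x,y)$ increases
near $\alpha=\pi/2$. Hence $\Omega_x$ is connected.

In the chart $(p,r)$, the minimizing lifts lie within $O(\varepsilon)$ of the convex set
\[
 \{|p|\leq\sin(\pi/4),\ |r|\leq\omega(p)\sin(\pi/4)\}.
\]
So their convex hull lies in the interior of the chart.
Let $y$ correspond to a boundary point of $\Omega_x$, and suppose that
$\tilde c(\gamma x,y)=\tilde c(x,y)$.
By symmetry, the segment from $x$ to $\gamma x$ in the chart of any point near $y$ stays
in $\cD$. Integrating the cross-curvature twice along it shows that
$\tilde c(x,\cdot)-\tilde c(\gamma x,\cdot)$ is convex in $(p,r)$ near $y$.
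This is the sliding mountain argument of \citet{km12}, as in Lemma~7 of \citet{sei}.
Near $y$, the set $\Omega_x$ is where all these differences are negative.
Thus $\Omega_x$ is connected and locally convex at each boundary point, so it is convex
by Tietze's theorem.

Condition (C1) now follows. Distinct minimizing lifts have distinct differentials,
which gives (C2). The Hessian extends smoothly past $\partial\Omega^*$, so (C3) holds with
$N$ invertible. Lemma~\ref{lem:pointwise} completes the proof.

\section{Discussion}\label{sec:disc}

The Jacobian inequality behaves like non-negative sectional curvature, even though it
refers to no metric. We do not know whether either condition implies the other in
dimension four or more. In particular, we do not know whether all the manifolds in
Theorem~\ref{thm:bundle} admit non-negative sectional curvature.
Nor do we know whether the bound in Theorem~\ref{thm:main}(c) can be lowered to $2^n$,
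the value for the torus.

Condition (C3) enters the proof of Theorem~\ref{thm:main} only through the second derivative
estimate, and it would be of interest to remove it.
Our hypothesis, like Sei's theorem, concerns all $c$-convex potentials.
It does not rule out a concave likelihood on a restricted family of potentials.
On the sample spaces excluded here, such families are the remaining possibility.

\end{document}
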